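\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\n{\mathfrak n}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\def\Exp{\mathrm{Exp}}

\begin{document}
\title{\bf Billiard Arrays and simple Borel Anosov representations of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed oriented surface of genus at least $2$, and let $d\geq 3$. Using Billiard Arrays, we construct representations $\pi_1(S)\to\PSL_d(\R)$ that are Borel Anosov along all simple geodesics and yet are not discrete. We show that every non-Hitchin component of the character variety contains an open set of them. This answers a question of Tholozan and Wang for every $d\geq3$. We deduce that the mapping class group is not ergodic on the component of the $\SL_3(\R)$ character variety that contains no Anosov representation.

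\bigskip\noindent
{\bf Keywords}. Anosov representation, mapping class group, character variety, flag.\hfil\break
{\bf 2020 Mathematics Subject Classification}. Primary: 22E40. Secondary: 57K20, 14M15.
\end{abstract}

\section{Introduction}

We start with an informal picture. Let $S$ be a closed oriented hyperbolic surface of genus $g\geq2$, and let $\rho$ be a representation of $\Gamma=\pi_1(S)$ by $d\times d$ matrices. Travel along a geodesic of $S$ and record the singular values of the holonomy. The representation is \emph{Borel Anosov} when each ratio of consecutive singular values grows exponentially, at a rate that is uniform over all geodesics \cite{Lab,GW,BPS}. Such a representation is discrete.

\medskip\noindent
Now require this growth only along the geodesics that do not cross themselves. The resulting representations are called \emph{simple Borel Anosov}. They were introduced by Tholozan and Wang \cite{TW}, following Minsky's primitive stable representations \cite{Min}. They form an open set on which the mapping class group acts properly discontinuously. In \cite[Question~1.6]{TW} it is asked whether a simple Borel Anosov representation into $\SL_d(\C)$ can fail to be Borel Anosov, in particular when $d=3$.

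\medskip\noindent
We have three main results. They hold for every genus $g\geq2$.
\begin{enumerate}
\item[(i)] For every $d\geq3$ there is a nonempty open set of simple Borel Anosov representations into $\SL_d(\R)$, none of which is discrete. The same holds for $\SL_d(\C)$.
\item[(ii)] For every $d\geq3$, each non-Hitchin component of the $\PSL_d(\R)$ character variety contains such an open set.
\item[(iii)] The mapping class group is not ergodic on any component of the $\SL_3(\R)$ character variety.
\end{enumerate}
The case $d=2$ of the question is related to problems of Bowditch \cite{Bow}, and our method does not reach it.

\medskip\noindent
We compare these statements with earlier work. For $d\geq4$, Tholozan and Wang construct non-discrete representations into $\SL_d(\C)$ that have one prescribed singular value gap along simple geodesics. They remark that their construction does not seem to give all the gaps. We also recall an announcement by Remfort-Aurat of simple-stable representations into $\mathrm{PU}(2,1)$ that are not convex cocompact. We have not consulted that work; it would bear on the complex case $d=3$, and we claim no priority for that case.

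\medskip\noindent
For $\PSL_2(\R)$, Goldman conjectured that the mapping class group is ergodic on the components of non-maximal Euler class \cite{Gol}. For $\SL_3(\R)$ there are three components \cite{Hit}. One consists of Hitchin representations, and a second contains the Anosov representations of Barbot \cite{Bar}. Ergodicity fails on these two because Anosov representations form a domain of discontinuity \cite{GW}. The third component contains no Anosov representation, by Faraco and Rungi \cite[Theorem~B]{FR}. The new content of (iii) concerns this third component.

\medskip\noindent
We now outline the construction. Cut $S$ into pairs of pants. Up to sliding its endpoints, an essential simple arc in a pair of pants has one of six forms. Suppose that the three boundary curves of each pair of pants have regular unipotent holonomy. Then each arc determines two flags, and we ask that these be opposite. We show that under these finitely many conditions, the pants can be joined by long collars to give a simple Borel Anosov representation. The pants groups need not be discrete.

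\medskip\noindent
The pants come from Terwilliger's Billiard Arrays \cite{Ter}. Such an array encodes three flags by a triangular array of lines, and is classified by a nonzero scalar on each white $3$-clique. Three features of this theory will be used. The path-sum formula for the lines lets us find unipotent maps that fix the three flags, have product $I$, and lie arbitrarily near $I$. The classification lets us prescribe the signs of the scalars. The product of the scalars is the holonomy around the array, and its sign controls the Stiefel--Whitney class in our construction.

\medskip\noindent
Some further ingredients are borrowed. The scalars of a Billiard Array correspond to the triple ratios of Fock and Goncharov, and the twist in Section~6 is a shear in their sense \cite{FG}. Joining pants by long collars is the plumbing construction for Kleinian groups \cite{Kra}. The estimate in Lemma~\ref{lem:product} is the usual one for products of proximal maps \cite{Ben}.

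\medskip\noindent
Sections 2 and 3 collect background on representations and on Billiard Arrays. In Sections 4--6 we construct the pants. Section 7 treats the collars, and Section 8 assembles the surface. The main results are proved in Section 9.

\section{Preliminaries}

For the whole paper fix integers $d\geq3$ and $g\geq2$. Put $N=d-1$ and $V=\R^d$. Subscripts $1,2,3$ on flags and on triples of maps are read modulo $3$.

\medskip\noindent
A \emph{flag} $F$ is a chain of subspaces $0=F^0\subset F^1\subset\cdots\subset F^d=V$ with $\dim F^k=k$. Flags $F,F'$ are \emph{opposite} if $F^k\cap F'^{\,d-k}=0$ for all $k$. Let $\n(F)$ be the space of linear maps $a$ such that $aF^k\subseteq F^{k-1}$ for $k\geq1$. The group $\mathcal N(F)=I+\n(F)$ acts simply transitively on the flags opposite to $F$.

\medskip\noindent
An element of $\n(F)$ or $\mathcal N(F)$ is \emph{regular} if it has a single Jordan block. Equivalently, its superdiagonal entries in a basis adapted to $F$ are all nonzero. Let $A\in\mathcal N(F)$ be regular. Its invariant subspaces are the $F^k$, and over $\C$ they are the complexified $F^k$. A traceless map commuting with $A$ lies in $\n(F)$.

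\medskip\noindent
Let $G=\PSL_d(\R)$. Let $\tilde G$ be its universal cover, with exponential map $\Exp$, and let $Z$ be the kernel of $\tilde G\to G$. The kernel of $\tilde G\to\SL_d(\R)$ is $\{\pm1\}$, where $-1$ is represented by a full rotation of a plane. For odd $d$ we have $Z=\{\pm1\}$. For even $d$ we have $Z=\{\pm1,\pm\omega\}$, where $\pm\omega$ are the lifts of $-I$. In that case conjugation by
\[
D={\rm diag}(-1,1,\ldots,1)
\]
exchanges $\omega$ and $-\omega$. For a unipotent $A$ write $\tilde A=\Exp(\log A)$. The map $A\mapsto\tilde A$ is a homomorphism on each $\mathcal N(F)$. The \emph{class} of a representation $\Gamma\to G$ is the obstruction in $Z$ to lifting it to $\tilde G$. It is constant on connected components.

\medskip\noindent
Write $\sigma_1\geq\cdots\geq\sigma_d$ for singular values, and put
\[
{\rm gap}(Y)=\min_{1\leq k\leq N}\log\frac{\sigma_k(Y)}{\sigma_{k+1}(Y)}.
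\]
Note that ${\rm gap}(Y^{-1})={\rm gap}(Y)$. Multiplying $Y$ on either side by an element of a compact set changes ${\rm gap}(Y)$ by a bounded amount. Write $S=\Gamma\backslash\mathbb H^2$. Fix $o\in\mathbb H^2$, and fix $R$ larger than the diameter of $S$.

\begin{definition}\label{def:simple}
Let $\Gamma_s$ be the set of $\gamma\in\Gamma$ such that some lift of a complete simple geodesic of $S$ passes within $R$ of both $o$ and $\gamma o$. A representation $\rho$ of $\Gamma$ is \emph{simple Borel Anosov} if there are $c,C>0$ such that
\[
{\rm gap}(\rho(\gamma))\geq c\,{\rm dist}(o,\gamma o)-C\qquad(\gamma\in\Gamma_s).
\]
\end{definition}

\noindent
By \cite{BG}, this says that the associated flat bundle has a dominated splitting into lines over the set of simple geodesics. That is the formulation used in \cite{Wang,TW}. We will quote the following three results.

\begin{lemma}[\cite{Wang,TW}]\label{lem:open}
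The simple Borel Anosov representations form an open set. The constants $c,C$ may be chosen locally uniformly.
\end{lemma}

\begin{lemma}[\cite{Hit,Lab}]\label{lem:hitchin}
The space of conjugacy classes of reductive representations $\Gamma\to G$ has $|Z|$ components besides its Hitchin components. Hitchin representations are Borel Anosov, and hence discrete.
\end{lemma}

\begin{lemma}[{Zassenhaus, see \cite[Theorem~8.16]{Rag}}]\label{lem:zass}
There is an open neighborhood $\Omega$ of $I$ in $\SL_d(\C)$ with the following property. For every discrete subgroup $\Lambda$, the set $\Lambda\cap\Omega$ lies in a connected nilpotent subgroup.
\end{lemma}

\noindent
By Lie's theorem, the elements of $\Lambda\cap\Omega$ then have a common eigenvector in $\C^d$. Shrinking $\Omega$, we assume that $D\Omega D^{-1}=\Omega$.

\section{Billiard Arrays}

We recall what we need from \cite{Ter}. Let $\Delta_N$ be the set of triples $(r,s,t)$ of nonnegative integers with sum $N$. Its elements are called \emph{locations}. Two locations are adjacent if their difference is a permutation of $(1,-1,0)$. The $3$-cliques of the form $\{(r+1,s,t),(r,s+1,t),(r,s,t+1)\}$ are \emph{black}, and the others are \emph{white}. White cliques exist since $N\geq2$.

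\begin{definition}
A \emph{Billiard Array} assigns a one-dimensional subspace $B_\lambda\subset V$ to each $\lambda\in\Delta_N$, subject to two conditions. The subspaces along any row parallel to a side of $\Delta_N$ are independent. The three subspaces on any black clique are dependent.
\end{definition}

\noindent
A Billiard Array determines three mutually opposite flags $F_1,F_2,F_3$. Here $F_i^k$ is the sum of the $B_\lambda$ for which the $i$th coordinate of $\lambda$ is at least $d-k$. We have
\[
B_{(r,s,t)}=F_1^{d-r}\cap F_2^{d-s}\cap F_3^{d-t}
\]
by \cite[Corollary~11.2]{Ter}. In particular the corners carry the lines $F_i^1$. The side joining corners $i$ and $j$ carries the decomposition of $V$ determined by $F_i$ and $F_j$.

\medskip\noindent
Let $\{\lambda,\mu,\nu\}$ be a black clique. The \emph{transport} $B_\lambda\to B_\mu$ sends $u$ to the unique $v$ such that $u+v\in B_\nu$. Clockwise transport around a white clique is multiplication by a nonzero scalar, called the \emph{value} of the clique. The following facts are proved in \cite{Ter}.
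\begin{enumerate}
\item[(B1)] Clockwise transport around a cycle is multiplication by the product of the values that the cycle encloses \cite[Proposition~18.6]{Ter}.
\item[(B2)] The values may be prescribed arbitrarily in $\R\setminus\{0\}$. One may choose spanning vectors for the $B_\lambda$ so that each transport is given by a Laurent monomial in the values, with coefficient $1$ \cite[Propositions~16.14, 18.7 and Corollary~18.8]{Ter}.
\item[(B3)] Expand the vector at $\lambda=(r,s,t)$ in the vectors on the side $t=0$. The coefficient at a location $\mu=(r',s',0)$ with $r'\geq r$ and $s'\geq s$ is $(-1)^t$ times the sum, over all shortest paths from $\lambda$ to $\mu$, of the product of the transport scalars along the path. The other coefficients vanish, and the other two sides behave in the same way \cite[Proposition~16.11]{Ter}.
\end{enumerate}

\noindent
For $1\leq p\leq d$ pick nonzero vectors
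\begin{equation}\label{eq:bases}
u_p\in B_{(d-p,\,p-1,\,0)},\qquad v_p\in B_{(0,\,p-1,\,d-p)}.
\end{equation}
Then $u_1,\ldots,u_k$ span $F_1^k$ and $v_1,\ldots,v_k$ span $F_3^k$. Each of $u_{k+1},\ldots,u_d$ and $v_{k+1},\ldots,v_d$ is a basis of $F_2^{d-k}$.

\begin{definition}
The array is \emph{nondegenerate} if $v_k$ has a nonzero $u_{k+1}$-coefficient for $1\leq k\leq N$, and this remains true after each cyclic permutation of the corners.
\end{definition}

\begin{lemma}\label{lem:nondeg}
There exist nondegenerate Billiard Arrays for which the product of all the values has either prescribed sign.
\end{lemma}
\begin{proof}
By (B2) and (B3), each of the finitely many coefficients in question is a Laurent polynomial in the values. When all values are $1$, it is a positive number of paths, up to sign. So none of these polynomials is zero, and they are simultaneously nonzero at some point of every orthant.
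\end{proof}

\noindent
Let $\Theta_i$ be the element of $\mathcal N(F_i)$ that sends $F_{i+1}$ to $F_{i+2}$. The product $\Theta=\Theta_2\Theta_3\Theta_1$ exchanges $F_1$ and $F_2$. It therefore preserves the plane $F_1^1+F_2^1$.

\begin{lemma}\label{lem:theta}
The determinant of $\Theta$ on $F_1^1+F_2^1$ has the sign of $(-1)^d$ times the product of all the values.
\end{lemma}
\begin{proof}
Let $\tau_{ij}:F_i^1\to F_j^1$ be the transport along a side. Each edge on the side from corner $1$ to corner $2$ lies in a black clique whose third line is contained in $F_3^{d-1}$. Hence transport along such an edge induces $-1$ on $V/F_3^{d-1}$. The map $\Theta_3$ induces the identity on this quotient and sends $F_1^1$ to $F_2^1$. So $\Theta_3=(-1)^N\tau_{12}$ on $F_1^1$. In the same way $\Theta_1=(-1)^N\tau_{23}$ on $F_2^1$, and $\Theta_2=(-1)^N\tau_{31}$ on $F_3^1$.

Since $\Theta_i$ is the identity on $F_i^1$, we find that $\Theta=(-1)^N\tau_{12}$ on $F_1^1$ and $\Theta=\tau_{31}\tau_{23}$ on $F_2^1$. The determinant is therefore $(-1)^{N+1}$ times the scalar $\tau_{31}\tau_{23}\tau_{12}$. Now apply (B1) to the boundary of $\Delta_N$.
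\end{proof}

\section{Nilpotent triples}

In this section the Billiard Array is assumed to be nondegenerate. Abbreviate $\n_i=\n(F_i)$, and define
\[
\mathcal S=\{(a_1,a_2,a_3)\in\n_1\times\n_2\times\n_3\;:\;a_1+a_2+a_3=0\}.
\]
For $a\in\n_1$, let $(a_{pq})$ be its strictly upper triangular matrix in the basis $u_1,\ldots,u_d$ of (\ref{eq:bases}).

\begin{lemma}\label{lem:free}
We have $\n_1+\n_2+\n_3=\mathfrak{sl}_d(\R)$. The entries $a_{pq}$ of the first component with $q\geq p+2$ form a system of linear coordinates on $\mathcal S$. Each entry $a_{k,k+1}$ is a nonzero linear form on $\mathcal S$.
\end{lemma}
\begin{proof}
The sum $\n_2+\n_3$ is direct. It consists of the maps whose diagonal in the basis $v_1,\ldots,v_d$ is zero. Let $\pi_k$ be the projection onto $F_3^k$ along $F_2^{d-k}$. A traceless map $a$ lies in $\n_2+\n_3$ if and only if ${\rm tr}(\pi_ka)=0$ for $1\leq k\leq N$.

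In the basis $u_1,\ldots,u_d$ we have
\[
\pi_k=\begin{pmatrix}I_k&0\\ M_k&0\end{pmatrix},
\qquad
{\rm tr}(\pi_ka)=\sum_{p\leq k<q}(M_k)_{qp}\,a_{pq}\quad(a\in\n_1).
\]
The only superdiagonal entry of $a$ in this sum is $a_{k,k+1}$. The vector $\pi_ku_k$ is a nonzero multiple of $v_k$, so $(M_k)_{k+1,k}\neq0$ by nondegeneracy. Thus the $N$ linear forms ${\rm tr}(\pi_k\,\cdot\,)$ are independent on $\n_1$, and their vanishing expresses the superdiagonal entries in terms of the others. This proves the first two assertions.

Suppose that $a_{k,k+1}$ vanishes on $\mathcal S$. Then $(M_k)_{k+1,k}$ is the only nonzero entry of $M_k$. If $k\geq2$, then $\pi_ku_1=u_1$ and so $F_1^1\subseteq F_3^{d-1}$. If $k=1$, then $F_3^1\subseteq F_1^2\subseteq F_1^{d-1}$, because $d\geq3$. Both conclusions are impossible, as $F_1$ and $F_3$ are opposite.
\end{proof}

\begin{proposition}\label{prop:nilp}
There is $(a_1,a_2,a_3)\in\mathcal S$ such that for each $i$:
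\begin{enumerate}
\item[\rm(i)] $a_i$ is regular;
\item[\rm(ii)] for $1\leq k\leq d/2$, the map $F_{i+1}^k\to V/F_{i+1}^{d-k}$ induced by $a_i$ is invertible.
\end{enumerate}
\end{proposition}
\begin{proof}
We require that finitely many polynomials on the vector space $\mathcal S$ be nonzero at one point. It is enough to show that none of them vanishes identically. The hypotheses are cyclically symmetric, so we take $i=1$. For (i) use Lemma~\ref{lem:free}.

The map in (ii) is the block of $(a_{pq})$ with rows $1,\ldots,k$ and columns $d-k+1,\ldots,d$. Since $d-k\geq2$, Lemma~\ref{lem:free} allows us to set $a_{p,\,p+d-k}=1$ for $1\leq p\leq k$, and to set the other coordinates equal to $0$. The block contains a superdiagonal entry of $(a_{pq})$ only when $d=2k$. In that case $k\geq2$, and the entry is in the lower left corner. So the block is lower triangular with unit diagonal.
\end{proof}

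\section{Admissible triples}

\begin{definition}\label{def:adm}
An \emph{admissible triple} consists of regular unipotent maps $A_i\in\mathcal N(F_i)$, $i=1,2,3$, for some flags $F_1,F_2,F_3$, such that:
\begin{enumerate}
\item[(i)] $A_1A_2A_3=\pm I$;
\item[(ii)] the flags $F_1,F_2,F_3$ are mutually opposite;
\item[(iii)] $A_iF_{i+1}$ is opposite to $F_{i+1}$ for each $i$.
\end{enumerate}
The \emph{class} of the triple is $\tilde A_1\tilde A_2\tilde A_3\in Z$.
\end{definition}

\noindent
The class makes sense for all unipotent triples satisfying (i), and it is locally constant on them.

\medskip\noindent
Let $\iota:\SL_2(\R)\to\SL_d(\R)$ be the irreducible representation. We normalize it to send rotations to orthogonal matrices, upper triangular matrices to upper triangular matrices, and ${\rm diag}(\lambda,\lambda^{-1})$ to ${\rm diag}(\lambda^N,\lambda^{N-2},\ldots,\lambda^{-N})$.

\begin{example}\label{ex:fuchs}
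The unipotent matrices
\[
\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\-2&1\end{pmatrix},\qquad
\begin{pmatrix}-1&2\\-2&3\end{pmatrix}
\]
have product $-I$ and distinct fixed points on the projective line. The $\iota$-equivariant flags at distinct points of this line are opposite. So the images of these matrices under $\iota$ form an admissible triple. For even $d$ its class is $\omega$ or $-\omega$.
\end{example}

\begin{proposition}\label{prop:small}
Let $F_1,F_2,F_3$ be the flags of a nondegenerate Billiard Array. There is an admissible triple of class $1$ with these flags and with $A_1,A_2,A_3\in\Omega$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:free}, multiplication
\[
\mathcal N(F_1)\times\mathcal N(F_2)\times\mathcal N(F_3)\to\SL_d(\R)
\]
is a submersion at $(I,I,I)$. Its fiber there has tangent space $\mathcal S$. Hence there are curves $A_i(t)=I+ta_i+O(t^2)$ in $\mathcal N(F_i)$ with product $I$, where the $a_i$ come from Proposition~\ref{prop:nilp}. Take $t\neq0$ small. Then each $A_i(t)$ is regular and lies in $\Omega$. The class is $1$ by continuity.

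It remains to check Definition~\ref{def:adm}(iii). Write $A=A_i(t)$ and $F=F_{i+1}$, and let $k\leq d/2$. Since $F^k\subseteq F^{d-k}$, the maps $A^{\pm1}$ and $A^{\pm1}-I=\pm ta_i+O(t^2)$ induce the same map $F^k\to V/F^{d-k}$. This map is invertible, so $A^{\pm1}F^k\cap F^{d-k}=0$. The case of $A^{-1}$ gives $F^k\cap AF^{d-k}=0$. Together these cover all the required intersections.
\end{proof}

\noindent
We call a triple as in Proposition~\ref{prop:small} \emph{small}.

\section{Twisting along the sides}

We will also need a triple of class $-1$. We obtain it by rescaling the lines on the three sides of an array.

\begin{proposition}\label{prop:minus}
There is an admissible triple of class $-1$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:nondeg} and~\ref{lem:theta}, there is a nondegenerate Billiard Array such that $\Theta$ reverses the orientation of the plane $F_1^1+F_2^1$. Let $(A_1,A_2,A_3)$ be a small triple for this array.

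Let $h=(h_1,\ldots,h_d)$ consist of nonzero reals with $h_p=h_{d+1-p}$. Let $H_{ij}$ multiply the $p$th line on the side joining corners $i,j$ by $h_p$. By the symmetry of $h$, it does not matter from which end we count. Define
\[
A_i'=H_{i-1,i}^{-1}\,A_i\,H_{i,i+1}.
\]
Both $H_{i-1,i}$ and $H_{i,i+1}$ preserve $F_i$ and act on $F_i^p/F_i^{p-1}$ by $h_p$. So $A'_i\in\mathcal N(F_i)$. Clearly $A_1'A_2'A_3'=I$.

The new triple is admissible if finitely many Laurent polynomials in $h$ are nonzero. They are nonzero at $h=(1,\ldots,1)$. So the triple is admissible for some $h$ with $h_1=h_d<0$ and all other entries positive. The class is constant on this orthant, and we compute it at $h=(-1,1,\ldots,1,-1)$.

For this $h$ the $H_{ij}$ lie in $\SL_d(\R)$, and
\[
H_{31}=\Theta_1H_{12}\Theta_1^{-1},\qquad
H_{23}=\Theta_3H_{31}\Theta_3^{-1},\qquad
H_{12}=\Theta_2H_{23}\Theta_2^{-1}.
\]
Write $H_{12}=\exp(\pi\zeta)$, where $\zeta$ is a complex structure on the $(-1)$-eigenspace $F_1^1+F_2^1$ and is zero on the $1$-eigenspace. Put $\tilde H_{12}=\Exp(\pi\zeta)$. This lift depends only on the orientation defined by $\zeta$, since the complex structures defining a given orientation form a connected set. Reversing the orientation multiplies the lift by $\Exp(-2\pi\zeta)=-1$.

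Define $\tilde H_{31}=\tilde\Theta_1\tilde H_{12}\tilde\Theta_1^{-1}$ and $\tilde H_{23}=\tilde\Theta_3\tilde H_{31}\tilde\Theta_3^{-1}$. The map $\Theta$ commutes with $H_{12}$ and reverses the orientation of its $(-1)$-eigenspace. Hence
\begin{equation}\label{eq:sign}
\tilde\Theta_2\tilde H_{23}\tilde\Theta_2^{-1}=-\tilde H_{12}.
\end{equation}
The subgroup $\{\tilde A: A\in\mathcal N(F_i)\}$ is normalized by every lift of an element that preserves $F_i$. For $i=1$ it therefore contains
\[
\tilde H_{31}^{-1}\tilde A_1\tilde H_{12}
=\tilde\Theta_1\,\bigl(\tilde H_{12}^{-1}\tilde\Theta_1^{-1}\tilde A_1\tilde H_{12}\bigr).
\]
So this element equals $\tilde A_1'$. The same argument gives $\tilde A_3'=\tilde H_{23}^{-1}\tilde A_3\tilde H_{31}$. With (\ref{eq:sign}) it gives $\tilde A_2'=-\tilde H_{12}^{-1}\tilde A_2\tilde H_{23}$. Multiplying, we get $\tilde A_1'\tilde A_2'\tilde A_3'=-1$.
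\end{proof}

\section{Collars}

For real $\varepsilon$ define
\[
\xi_\varepsilon=\begin{pmatrix}0&1\\ \varepsilon^2&0\end{pmatrix},\qquad
T_\varepsilon=\iota(\exp\xi_\varepsilon).
\]
For $\varepsilon>0$ define
\[
J_\varepsilon=\begin{pmatrix}0&\varepsilon^{-1}\\-\varepsilon&0\end{pmatrix},\qquad
K_\varepsilon=\iota(J_\varepsilon).
\]
Then $J_\varepsilon\xi_\varepsilon J_\varepsilon^{-1}=-\xi_\varepsilon$. Consequently $K_\varepsilon T_\varepsilon K_\varepsilon^{-1}=T_\varepsilon^{-1}$. Also $K_\varepsilon^2=\pm I$. The map $T_0$ is regular unipotent, and its flag is the standard flag $E$.

\medskip\noindent
Given an admissible triple, choose $g_i$ with $\det g_i=\pm1$ and $A_i=g_iT_0g_i^{-1}$. Then $g_iE=F_i$. We call $g_i$ a \emph{frame}, and $\det g_i$ its \emph{sign}. For odd $d$ we take all signs to be $+1$.

\begin{lemma}\label{lem:openup}
For small $\varepsilon$ there are continuous $g_i(\varepsilon)$, with $g_i(0)=g_i$ and constant determinant, such that the maps $A_i(\varepsilon)=g_i(\varepsilon)T_\varepsilon g_i(\varepsilon)^{-1}$ satisfy
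\[
A_1(\varepsilon)A_2(\varepsilon)A_3(\varepsilon)=A_1A_2A_3.
\]
\end{lemma}
\begin{proof}
By the implicit function theorem, it suffices to show that the product is a submersion in the frames at $\varepsilon=0$. After right translation, the image of its differential contains
\[
(1-{\rm Ad}A_1)\,\mathfrak{sl}_d(\R)+{\rm Ad}A_1\,(1-{\rm Ad}A_2)\,\mathfrak{sl}_d(\R).
\]
A traceless $y$ orthogonal to this space under the trace form commutes with $A_1$, and then with $A_2$. So $y\in\n(F_1)\cap\n(F_2)=0$.
\end{proof}

\noindent
The next estimate is uniform in the integers $m_j$. These will count the turns that a geodesic makes inside each collar.

\begin{lemma}\label{lem:product}
Let $\mathcal X$ be a compact set of invertible matrices such that $XE$ is opposite to $E$ for all $X\in\mathcal X$. For every sufficiently small $\varepsilon>0$, all $n\geq1$, all $m_j\in\mathbb Z$ and all $X_j\in\mathcal X$,
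\[
{\rm gap}\bigl(T_\varepsilon^{m_1}K_\varepsilon X_1\cdots T_\varepsilon^{m_n}K_\varepsilon X_n\bigr)
\;\geq\;\sum_{j=1}^n(1+\varepsilon|m_j|).
\]
\end{lemma}
\begin{proof}
We have
\[
\exp(m\xi_\varepsilon)J_\varepsilon=
\begin{pmatrix}-\sinh m\varepsilon&\varepsilon^{-1}\cosh m\varepsilon\\
-\varepsilon\cosh m\varepsilon&\sinh m\varepsilon\end{pmatrix}.
\]
Let $\lambda_m$ be the norm of this matrix. Then $\lambda_m\geq e^{\varepsilon|m|}/(2\varepsilon)$. After division by $\lambda_m$, the matrix is within $O(\varepsilon)$ of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, uniformly in $m$. Its singular value decomposition therefore has the form
\begin{equation}\label{eq:svd}
Q\,{\rm diag}(\lambda_m,\lambda_m^{-1})\,Q',\qquad Q=I+O(\varepsilon),\quad Q'=J_1+O(\varepsilon),
\end{equation}
where $Q,Q'$ are rotations.

Fix $k$ with $1\leq k\leq N$. Let $f=e_1\wedge\cdots\wedge e_k$, and let $\Pi$ be the orthogonal projection of $\wedge^kV$ onto $\R f$. Put
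\[
Y_j=T_\varepsilon^{m_j}K_\varepsilon X_j,\qquad
W_j=\wedge^k(K_1X_j),\qquad
\mu_j=\lambda_{m_j}^{k(d-k)}.
\]
By (\ref{eq:svd}),
\[
\wedge^kY_j=\mu_j(\Pi W_j+O(\varepsilon)).
\]
The matrix $K_1$ is antidiagonal. So $\langle W_jf,f\rangle$ is, up to sign, the lower left $k\times k$ minor of $X_j$. This minor is nonzero because $X_jE^k\cap E^{d-k}=0$. Hence there are $0<b\leq b'$, depending only on $\mathcal X$, with $|\langle W_jf,f\rangle|\geq b$ and $\|W_j\|\leq b'$.

Put $\eta=b/(4b')$, and consider the cone of vectors $w$ with $\|w-\Pi w\|\leq\eta\|\Pi w\|$. For $w$ in this cone, $\|\Pi W_jw\|\geq\frac34b\|\Pi w\|$. Take $\varepsilon$ so small that the error term above has norm at most $\eta b/4$. Then $\wedge^kY_j$ preserves the cone, and multiplies $\|\Pi w\|$ by at least $b\mu_j/2$. So $Y=Y_1\cdots Y_n$ satisfies
\[
\|\wedge^kY\|\geq\prod_j b\mu_j/2.
\]
The two largest singular values of $\wedge^k(T_\varepsilon^{m_j}K_\varepsilon)$ are $\mu_j$ and $\mu_j\lambda_{m_j}^{-2}$. Therefore
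\[
\|\wedge^2(\wedge^kY)\|\leq\prod_j(b'\mu_j/\lambda_{m_j})^2.
\]
Combining these bounds,
\[
\frac{\sigma_k(Y)}{\sigma_{k+1}(Y)}=\frac{\|\wedge^kY\|^2}{\|\wedge^2(\wedge^kY)\|}
\geq\prod_j\Bigl(\frac{b\,e^{\varepsilon|m_j|}}{4b'\varepsilon}\Bigr)^2 .
\]
This gives the claim once $b/(4b'\varepsilon)\geq2$.
\end{proof}

\section{Assembling the surface}

Decompose $S$ into $2g-2$ pairs of pants whose dual graph is a tree with a loop attached at each of its $g$ leaves. We call the decomposing geodesics \emph{cuffs}, and we thicken each one to a thin annulus.

\medskip\noindent
Assign a framed admissible triple to each pair of pants, with one frame for each boundary curve. We want the two frames that meet at each cuff to have the same sign. For odd $d$ this is automatic. For even $d$ we proceed as follows. At a leaf, two of the three frames have the same sign, and we assign these two to the loop. This is allowed, since any permutation of the boundary curves is induced by an orientation-preserving homeomorphism. Replacing $A_i,g_i$ by $DA_iD^{-1},Dg_i$ reverses all three signs of a triple. Working outward from a root of the tree, we use this replacement to match the signs on the remaining cuffs. The replacement preserves smallness. It fixes the classes $\pm1$ and exchanges $\pm\omega$.

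\medskip\noindent
In each pair of pants choose a base point, and disjoint embedded paths $\delta_1,\delta_2,\delta_3$ from it to marked points on the boundary. Let $\partial_i$ be the oriented boundary loop at the end of $\delta_i$. Choose the paths so that the loops $x_i=\delta_i\partial_i\delta_i^{-1}$ satisfy $x_1x_2x_3=1$. In each annulus choose an arc $\chi$ joining the two marked points.

\begin{definition}
For small $\varepsilon>0$, and with the notation of Lemma~\ref{lem:openup}, assign the following matrices to paths:
\[
\delta_i\mapsto g_i(\varepsilon),\qquad
\partial_i\mapsto T_\varepsilon,\qquad
\chi\mapsto K_\varepsilon .
\]
\end{definition}

\noindent
Then $x_i\mapsto A_i(\varepsilon)$. The relation in each pair of pants holds up to sign by Lemma~\ref{lem:openup}. The relation in each annulus is $K_\varepsilon T_\varepsilon K_\varepsilon^{-1}=T_\varepsilon^{-1}$. So we have a homomorphism from the fundamental groupoid of $S$, on the chosen points, to $\mathrm{PGL}_d(\R)$. Since the signs match, a loop at a base point is sent to a matrix of determinant $1$. We obtain a representation $\rho_\varepsilon:\Gamma\to G$.

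\begin{lemma}\label{lem:class}
The class of $\rho_\varepsilon$ is the product of the classes of the triples.
\end{lemma}
\begin{proof}
Let $y_i=g_i(\varepsilon)\,d\iota(\xi_\varepsilon)\,g_i(\varepsilon)^{-1}$, and lift $A_i(\varepsilon)$ to $\Exp(y_i)$. Use primes for the data on the other side of a cuff. The path $\delta_i\chi\delta_j'^{-1}$ has a matrix in $\SL_d(\R)$ that conjugates $y'_j$ to $-y_i$. Hence, for any lift of this matrix, the relation in the annulus holds in $\tilde G$. The relation in a pair of pants fails by the element $\Exp(y_1)\Exp(y_2)\Exp(y_3)$ of $Z$. This element is continuous in $\varepsilon$, so it is the class of the triple. The obstruction is the product of these elements.
\end{proof}

\begin{proposition}\label{prop:glue}
For all sufficiently small $\varepsilon>0$, the representation $\rho_\varepsilon$ is simple Borel Anosov.
\end{proposition}
\begin{proof}
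In a pair of pants, an essential simple arc is determined by the boundary curves that contain its endpoints, up to isotopy with sliding endpoints \cite[Proposition~2.2]{FM}. So it is represented by one of the \emph{standard arcs}
\[
\delta_i^{-1}\delta_j\quad(i\neq j),\qquad \delta_{i+1}^{-1}x_i^{\pm1}\delta_{i+1}.
\]
At $\varepsilon=0$ these have the matrices $g_i^{-1}g_j$ and $g_{i+1}^{-1}A_i^{\pm1}g_{i+1}$. By Definition~\ref{def:adm}(ii),(iii), each of them sends $E$ to an opposite flag. This is an open condition. So for small $\varepsilon$ the matrices of all the standard arcs lie in a fixed compact set $\mathcal X$ as in Lemma~\ref{lem:product}. Fix $\varepsilon$ for which that lemma applies. Constants below may depend on $\varepsilon$.

Let $\ell$ be a lift to $\mathbb H^2$ of a complete simple geodesic. If the geodesic is not a cuff, it meets the pants in essential simple arcs, possibly with ends that spiral onto a cuff. Replace each arc by its standard arc. Join consecutive standard arcs by a power of a boundary loop followed by a crossing $\chi^{\pm1}$. Represent a spiraling end, or a cuff itself, by infinitely many turns around a boundary loop. This produces a bi-infinite path $P$ in $\mathbb H^2$. It crosses the same sequence of lifted cuffs as $\ell$, and any spiraling ends follow the same lifted cuffs in the same directions.

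Consider a finite subpath of $P$ between marked points. Recall that $K_\varepsilon^{-1}=\pm K_\varepsilon$ and $T_\varepsilon^m=K_\varepsilon^{-1}T_\varepsilon^{-m}K_\varepsilon$. Hence, after multiplication at both ends by matrices from a fixed finite set, the matrix $Y$ of the subpath is a product as in Lemma~\ref{lem:product}, up to sign. The length of the subpath is at most a constant times $\sum_j(1+|m_j|)$. It follows that
\begin{equation}\label{eq:path}
{\rm gap}(Y)\geq c_1\cdot({\rm length\ of\ the\ subpath})-C_1,
\end{equation}
where $c_1,C_1>0$ do not depend on $\ell$.

The matrix $Y$ depends only on the endpoints of the subpath in $\mathbb H^2$. Since $S$ is compact, $\log(\sigma_1(Y)/\sigma_d(Y))$ is at most an affine function of the distance between these endpoints. With (\ref{eq:path}), this shows that $P$ is a quasi-geodesic with uniform constants. It has the same endpoints at infinity as $\ell$. By the Morse lemma, $P$ and $\ell$ are at uniformly bounded Hausdorff distance.

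Now let $\gamma\in\Gamma_s$, and choose $\ell$ passing within $R$ of $o$ and $\gamma o$. Both points are at bounded distance from marked points of $P$. So $\rho_\varepsilon(\gamma)$ differs by bounded factors from $Y^{\pm1}$, where $Y$ is the matrix of the subpath between these marked points. The length of this subpath is at least ${\rm dist}(o,\gamma o)$ minus a constant. The required inequality follows from (\ref{eq:path}).
\end{proof}

\section{The main results}

\begin{theorem}\label{thm:main}
Let $d\geq3$ and $g\geq2$. For every $z\in Z$ there is a nonempty open subset of ${\rm Hom}(\Gamma,\PSL_d(\R))$ whose members have class $z$, are irreducible and simple Borel Anosov, and have non-discrete image. Every non-Hitchin component of the character variety contains the image of such a set.
\end{theorem}
\begin{proof}
Assign small triples to all the pants but one. At least one small triple is used, since $2g-2\geq2$. To the last pair of pants assign
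\begin{itemize}
\item a small triple, if $z=1$;
\item the triple of Proposition~\ref{prop:minus}, if $z=-1$;
\item the triple of Example~\ref{ex:fuchs}, if $z=\pm\omega$.
\end{itemize}
Take $\varepsilon>0$ small. By Proposition~\ref{prop:glue}, $\rho_\varepsilon$ is simple Borel Anosov. By Lemma~\ref{lem:class} it has class $z$, except that in the third case its class may be $-z$. In that event we conjugate it by $D$.

Base $\Gamma$ in a pair of pants that carries a small triple $(A_1,A_2,A_3)$. The maps $A_1,A_2$ lie in $\Omega$. They have no common invariant subspace in $\C^d$ other than $0$ and $\C^d$, because they are regular and their flags are opposite. Both properties are open. So for small $\varepsilon$, and for every $\rho$ near $\rho_\varepsilon$, the elements $\rho(x_1),\rho(x_2)$ have lifts to $\SL_d(\R)$ with the same two properties. Thus $\rho$ is irreducible. By Lemma~\ref{lem:zass} the preimage of $\rho(\Gamma)$ in $\SL_d(\R)$ is not discrete, and hence neither is $\rho(\Gamma)$. By Lemma~\ref{lem:open}, all $\rho$ near $\rho_\varepsilon$ are simple Borel Anosov.

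These representations are not discrete, so they lie outside the Hitchin components. Distinct classes give distinct components. By Lemma~\ref{lem:hitchin} we have reached all $|Z|$ non-Hitchin components.
\end{proof}

\noindent
The next corollary answers \cite[Question~1.6]{TW}.

\begin{corollary}
Let $d\geq3$ and $g\geq2$, and let $\mathbb F$ be $\R$ or $\C$. There is a nonempty open set of simple Borel Anosov representations $\Gamma\to\SL_d(\mathbb F)$ with non-discrete image. None of them is a limit of Borel Anosov representations.
\end{corollary}
\begin{proof}
Take $z=1$ in Theorem~\ref{thm:main}. The representation $\rho_\varepsilon$ lifts to $\SL_d(\R)$, and the construction in Lemma~\ref{lem:class} gives a lift with $x_i\mapsto A_i(\varepsilon)$. Lemmas~\ref{lem:open} and~\ref{lem:zass} apply to a neighborhood of this lift in ${\rm Hom}(\Gamma,\SL_d(\mathbb F))$, exactly as above. Borel Anosov representations are discrete, so they avoid this neighborhood.
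\end{proof}

\noindent
We finish with the mapping class group. It preserves the natural symplectic measure on the smooth part of the character variety \cite{Gol}.

\begin{corollary}
Let $d\geq3$ and $g\geq2$. Every component of the $\PSL_d(\R)$ character variety contains a nonempty open set that meets only finitely many of its translates under the mapping class group. In particular, the action is not ergodic on the component of the $\SL_3(\R)$ character variety that contains no Anosov representation.
\end{corollary}
\begin{proof}
We use the length comparison of \cite{Min,TW}. By Theorem~\ref{thm:main} and Lemma~\ref{lem:hitchin}, each component contains an irreducible simple Borel Anosov representation. Let $U$ be a small neighborhood of its conjugacy class, of finite positive measure.

For a closed curve $\alpha$, let $l(\alpha)$ be its hyperbolic length. Let $L_\rho(\alpha)$ be the logarithm of the ratio of the largest and smallest eigenvalue moduli of $\rho(\alpha)$. If $\alpha$ is simple, it has a representative in $\Gamma$ all of whose powers lie in $\Gamma_s$. So Lemma~\ref{lem:open} gives $M\geq1$ such that
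\[
M^{-1}l(\alpha)\leq L_\rho(\alpha)\leq M\,l(\alpha)
\]
for all $[\rho]\in U$ and all simple $\alpha$. A mapping class that sends a point of $U$ into $U$ therefore changes the length of each simple closed curve by a factor of at most $M^2$. Applying this to a finite filling system of simple curves, we see that there are only finitely many such mapping classes. Call their number $n$.

Choose $U'\subset U$ of positive measure less than $1/n$ times that of $U$. The union of the translates of $U'$ is invariant and has positive measure. It omits a subset of $U$ of positive measure. So the action is not ergodic.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bar} T.~Barbot. Three-dimensional Anosov flag manifolds. \emph{Geom. Topol.} 14 (2010) 153--191.
\bibitem{Ben} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires. \emph{Geom. Funct. Anal.} 7 (1997) 1--47.
\bibitem{BG} J.~Bochi and N.~Gourmelon. Some characterizations of domination. \emph{Math. Z.} 263 (2009) 221--231.
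\bibitem{BPS} J.~Bochi, R.~Potrie and A.~Sambarino. Anosov representations and dominated splittings. \emph{J. Eur. Math. Soc.} 21 (2019) 3343--3414.
\bibitem{Bow} B.~Bowditch. Markoff triples and quasifuchsian groups. \emph{Proc. London Math. Soc.} 77 (1998) 697--736.
\bibitem{FR} G.~Faraco and N.~Rungi. Branched real projective structures on surfaces, cyclic Higgs bundles and Anosov representations. arXiv:2611.12101.
\bibitem{FM} B.~Farb and D.~Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.
\bibitem{FG} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES} 103 (2006) 1--211.
\bibitem{Gol} W.~Goldman. Mapping class group dynamics on surface group representations. \emph{Proc. Sympos. Pure Math.} 74 (2006) 189--214.
\bibitem{GW} O.~Guichard and A.~Wienhard. Anosov representations: domains of discontinuity and applications. \emph{Invent. Math.} 190 (2012) 357--438.
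\bibitem{Hit} N.~Hitchin. Lie groups and Teichm\"uller space. \emph{Topology} 31 (1992) 449--473.
\bibitem{Kra} I.~Kra. Horocyclic coordinates for Riemann surfaces and moduli spaces I. \emph{J. Amer. Math. Soc.} 3 (1990) 499--578.
\bibitem{Lab} F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.} 165 (2006) 51--114.
\bibitem{Min} Y.~Minsky. On dynamics of $\mathrm{Out}(F_n)$ on $\PSL_2(\C)$ characters. \emph{Israel J. Math.} 193 (2013) 47--70.
\bibitem{Rag} M.~S.~Raghunathan. \emph{Discrete Subgroups of Lie Groups}. Springer, 1972.
\bibitem{Ter} P.~Terwilliger. Billiard Arrays and finite-dimensional irreducible $U_q(\mathfrak{sl}_2)$-modules. \emph{Linear Algebra Appl.} 461 (2014) 211--270.
\bibitem{TW} N.~Tholozan and T.~Wang. Simple Anosov representations of closed surface groups. arXiv:2307.02934.
\bibitem{Wang} T.~Wang. Anosov representations over closed subflows. arXiv:2112.11305.
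\end{thebibliography}

\end{document}
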